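\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\cB{{\mathcal B}}
\def\cC{{\mathcal C}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cH{{\mathcal H}}
\def\cK{{\mathcal K}}
\def\cM{{\mathcal M}}
\def\cW{{\mathcal W}}
\def\cZ{{\mathcal Z}}
\def\oY{\overline{Y}}
\def\oG{\overline{\Gamma}}
\def\wh{{\mathsf w}}
\def\Tr{\operatorname{Tr}}
\def\rk{\operatorname{rk}}
\def\sgn{\operatorname{sgn}}
\def\HS{{\mathrm{HS}}}

\begin{document}

\title[Harmonic forms in the middle degree]
{Index Bundles and Hyperbolic Groups:\\ Harmonic Forms in the Middle Degree}
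\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Singer's conjecture predicts that the universal cover of a closed negatively curved $2m$-manifold carries a non-zero $L^2$ harmonic $m$-form. We prove this for every closed aspherical smooth $2m$-manifold whose fundamental group is hyperbolic and cubulated. In particular, no such manifold fibers over the circle. For an arbitrary hyperbolic fundamental group, the prediction can fail only if the middle Novikov-Shubin invariant is at most $1$. In odd dimensions this invariant is always at most $1$, and the bound is sharp.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

In this paper we apply index theory to the existence half of Singer's conjecture. Let $M$ be a closed Riemannian manifold of dimension $2m$ with negative sectional curvature. The conjecture makes two assertions about $L^2$ harmonic forms on the universal cover of $M$: there are none outside degree $m$, and there are some in degree $m$. See \cite[Conjecture 11.1]{Lu} and \cite{KKL}. The second assertion says that the $L^2$-Betti number $b_m^{(2)}(M)$ is positive.

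Our main result, Theorem \ref{main}, is that $b_m^{(2)}(M)>0$ for every closed aspherical smooth $2m$-manifold whose fundamental group is hyperbolic and \emph{cubulated}, that is, acts properly and cocompactly on a CAT(0) cube complex. No curvature condition is imposed on $M$. This class contains the smooth manifolds produced by the strict hyperbolization of Charney and Davis \cite{CD}, by a theorem of Lafont and Ruffoni \cite{LR}. We also prove a statement for arbitrary manifolds: a non-zero higher signature over such a group forces harmonic forms in the middle degree on the corresponding cover.

For negatively curved manifolds, the existence of these forms was known in dimensions two and four, from the Gauss-Bonnet integrand \cite{Ch}. It was known for locally symmetric spaces \cite{Bo}, under strong pinching of the curvature \cite{DX,BB}, and, by a theorem of Gromov, for K\"ahler manifolds \cite{Gr}. To our knowledge, no general result covered the cubulated case. Higher index theory gives something weaker in great generality, namely that zero belongs to the \emph{spectrum} of the Laplacian in the middle degree, see Lott \cite{Lo}. The difficulty is to show that zero is an eigenvalue. The flat torus shows that this does not follow from the non-vanishing of the index alone.

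The idea we use to cross this gap is due to Benameur and Heitsch \cite{BH}. For a Dirac operator along the leaves of a foliation, they compare the $K$-theory index with the index bundle, which is the graded projection onto the kernel. They represent the index by an idempotent depending on a time $t$, and let $t\to\infty$. The transverse derivative of the idempotent grows with $t$, but the growth is offset when there is little spectrum near zero. If the spectral projections are transversely smooth and the Novikov-Shubin invariants are large enough, the index and the index bundle then have the same Chern character. In particular, a non-trivial index forces a non-trivial kernel.

We carry this out for the signature operator on a covering space, with commutators by functions on the Gromov compactification in the role of transverse derivatives. Two new features appear. First, over a hyperbolic group half a derivative is enough, whatever the dimension of $M$. The balance between growth and spectral density therefore works as soon as the middle Novikov-Shubin invariant exceeds $1$. Second, if the group acts on a cube complex, the commutator with a half-space has rank bounded independently of $t$. Then there is no growth to offset, and no spectral hypothesis is needed.

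Several other ingredients are borrowed. The use of finite rank commutators to control kernel projections comes from Linnell's proof of the Atiyah conjecture for free groups \cite{Li}, and we use a semifinite version of it. Making the signature operator invertible by splitting the forms at the middle degree is a device used in \cite{LLP}, under a spectral gap assumption; see also \cite{CST}. The class $e$ in Proposition \ref{vanish} is a form of the equivariant Euler class studied by Emerson and Meyer \cite{EM}.

The paper is arranged as follows. Section 1 sets up the notation. Section 2 recalls the signature class and gives a criterion for it to vanish. Section 3 introduces the regularity condition we need and verifies it for kernels of matrices over the group ring. Section 4 contains the main theorem and its proof, and Section 5 some consequences.

Only Propositions \ref{kernel} and \ref{closed}, and the statements which rest on them, require more of the group than hyperbolicity. We do not settle the existence assertion for all negatively curved manifolds. In that generality we prove only the alternative in Theorem \ref{strong}(ii). We say nothing about the vanishing half of Singer's conjecture.

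\section{Notation and Review}\label{review}

We fix a torsion-free word hyperbolic group $\Gamma$ with a finite symmetric generating set, and write $|g|$ for the word length. Let $Y$ be a Rips complex of $\Gamma$ with large parameter. It is contractible, and $\Gamma$ acts on it freely and cocompactly, so $B\Gamma=Y/\Gamma$. By \cite[Theorem 1.2]{BM}, the space $\oY=Y\cup\partial\Gamma$ is compact, metrizable and contractible. It contains $Y$ as an open subset, and the action of $\Gamma$ extends to it. Put $\oG=\Gamma\cup\partial\Gamma\subset\oY$. We use two standard properties of this compactification.
\begin{itemize}
\item[(H1)] If $U$ and $V$ are disjoint closed subsets of $\oG$, then some finite subset of $\Gamma$ meets every geodesic of the Cayley graph from $U\cap\Gamma$ to $V\cap\Gamma$.
\item[(H2)] If $f\in C(\oY)$ and $K\subset Y$ is compact, then the oscillation of $f$ on $gK$ tends to zero as $|g|\to\infty$.
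\end{itemize}

Let $M$ be a closed connected oriented Riemannian manifold of dimension $n\geq1$, and set $m=\lfloor n/2\rfloor$. Let $u:M\to B\Gamma$ be continuous, and let $X\to M$ be the pull-back of $Y\to B\Gamma$. It need not be connected. The lift $\tilde u:X\to Y$ is equivariant and proper.

Denote by $\Omega=\bigoplus_p\Omega^p$ the Hilbert space of complex $L^2$ forms on $X$, by $P_p$ the projection onto $\Omega^p$, and by $D$ the self-adjoint operator $d+d^*$. The Hodge decomposition is
$$
\Omega^p=\cH^p\oplus\cB^p\oplus\cC^p,
$$
where $\cH^p$ consists of the harmonic forms, and $\cB^p$, $\cC^p$ are the closures of the ranges of $d$, $d^*$. The space of closed $L^2$ forms is $\cZ^p=\cH^p\oplus\cB^p$. Each of the spaces $\cH^p$ and $\cC^p\oplus\cB^{p+1}$ reduces $D$, and $D$ is injective on the latter.

Let $\cK$ be a Hilbert space. A bounded operator $a$ on $\ell^2(\Gamma;\cK)$ which commutes with left translations has a matrix of the form $a(x,x')=\hat a(x^{-1}x')$. We call the operators $\hat a(g)$ on $\cK$ its \emph{coefficients}, and we have
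$$
\|a\|_\Gamma^2:=\Tr_\Gamma(a^*a)=\sum_{g\in\Gamma}\|\hat a(g)\|_\HS^2 ,
$$
where $\Tr_\Gamma$ is the von Neumann trace and $\|\cdot\|_\HS$ the Hilbert-Schmidt norm. This applies to $\Gamma$-invariant operators on $\Omega$. Indeed, a relatively compact Borel fundamental domain $\cF\subset X$ identifies $\Omega$ with $\ell^2(\Gamma;\cK)$, where $\cK$ is the space of $L^2$ forms on $\cF$.

Set $b_p^{(2)}(M;\Gamma)=\dim_\Gamma\cH^p$. This number is zero exactly when $\cH^p=0$. If $X$ is the universal cover we write $b_p^{(2)}(M)$. Let $N(\lambda)$ be the $\Gamma$-dimension of the spectral subspace of $|D|$ on $\cC^m$ for the interval $(0,\lambda]$. It is finite, and it is $O(\lambda^n)$ as $\lambda\to\infty$. The \emph{middle Novikov-Shubin invariant} is
$$
\alpha=\liminf_{\lambda\to0}\frac{\log N(\lambda)}{\log\lambda}\in[0,\infty].
$$
This is $\alpha_{m+1}$ in the notation of \cite{Lu}. It is normalized using $|D|$, whereas \cite{BH} uses $D^2$. If $\alpha>1$, then
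\begin{equation}\label{dini}
\int_0^1\lambda^{-1}\,dN(\lambda)<\infty .
\end{equation}

A function $f\in C(\oY)$ acts on $\Omega$ by multiplication by $f\circ\tilde u$, which we also denote by $f$. We call a bounded operator on $\Omega$ \emph{pseudolocal} if its commutator with every $f\in C(\oY)$ is compact. Note that $f$ is not required to vanish at infinity. The pseudolocal operators form a $C^*$-algebra, which contains all bounded bundle endomorphisms.

A \emph{smoothing} of $f$ is a bounded smooth function $h$ on $X$ such that $h-f$ and $dh$ tend to zero at infinity. Every $f\in C(\oY)$ is a uniform limit of its smoothings. To see this, choose $\varphi\in C_c^\infty(X)$ whose translates sum to $1$. By (H2), the function $h_0(z)=\sum_{x\in\Gamma}f(x)\varphi(x^{-1}z)$ is a smoothing of $f$. The difference $f-h_0\in C_0(X)$ is a uniform limit of functions in $C_c^\infty(X)$.

Set $\vartheta(x)=x(1+x^2)^{-1/2}$. By the Rellich lemma, $\theta(1+D^2)^{-1/2}$ is compact for every bounded bundle endomorphism $\theta$ which tends to zero at infinity.

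\begin{lemma}\label{calculus}
If $\phi$ is continuous on $[-\infty,\infty]$, then $\phi(D)$ is pseudolocal.
\end{lemma}

\begin{proof}
As $\vartheta$ and $1$ generate $C[-\infty,\infty]$, it suffices to show that $[\vartheta(D),h]$ is compact for a smoothing $h$. On the domain of $D$ we have
$$
\vartheta(D)=\frac1\pi\int_0^\infty\big(G_+(s)+G_-(s)\big)\,ds,\qquad G_\pm(s)=\big(D\pm i\sqrt{1+s^2}\big)^{-1}.
$$
Now $[G_\pm,h]=-G_\pm[D,h]G_\pm$, and $[D,h]$ is Clifford multiplication by $dh$. So $[G_\pm(s),h]$ is compact, with norm at most $\|dh\|_\infty(1+s^2)^{-1}$, and the integral of the commutators converges in norm.
\end{proof}

\section{The signature class}\label{signature}

Let $c$ denote Clifford multiplication on forms. For an oriented orthonormal coframe $e_1,\dots,e_n$, put $\gamma=i^{\lceil n/2\rceil}c(e_1)\cdots c(e_n)$. This is a self-adjoint involution. On each $\Omega^p$ it is a constant multiple of the Hodge star, and
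$$
\gamma D=(-1)^{n+1}D\gamma,\qquad \gamma\cH^p=\cH^{n-p},\qquad \gamma\cB^p=\cC^{n-p}.
$$
If $n$ is even, $(\Omega,\vartheta(D))$ is an equivariant Fredholm module over $C_0(Y)$, graded by $\gamma$. If $n$ is odd, its restriction to the $+1$ eigenspace of $\gamma$ is an ungraded one. In either case we obtain the \emph{signature class}
$$
\sigma(M,u)\in KK_n^\Gamma(C_0(Y),\C)\cong K_n(B\Gamma),
$$
which is the image under $u$ of the class of the signature operator of $M$. See \cite{Ka} for equivariant $KK$-theory. By the index theorem, the Chern character of $\sigma(M,u)$ agrees with $u_*(L(M)\cap[M])$ up to a non-zero constant in each degree, see for instance \cite{LP}. Hence $\sigma(M,u)\neq0$ whenever some higher signature of $(M,u)$ is non-zero. In particular,
\begin{equation}\label{essential}
u_*[M]\neq0\ \text{ in } H_n(B\Gamma;\Q)\quad\Longrightarrow\quad\sigma(M,u)\neq0 .
\end{equation}

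\begin{proposition}\label{vanish}
Suppose that $F$ is a $\Gamma$-invariant pseudolocal operator on $\Omega$ with
$$
F=F^*,\qquad F^2=1,\qquad \gamma F=(-1)^{n+1}F\gamma ,
$$
and that $f(F-\vartheta(D))$ is compact for every $f\in C_0(Y)$. Then $\sigma(M,u)=0$.
\end{proposition}

\begin{proof}
Let $\iota:C_0(Y)\to C(\oY)$ and $j:\C\to C(\oY)$ be the inclusions. With the conventions above on $\gamma$, the operator $F$ defines a class $\xi\in KK_n^\Gamma(C(\oY),\C)$. The last hypothesis gives $\iota^*\xi=\sigma(M,u)$. Since $F$ is an invariant self-adjoint involution, the cycle representing $j^*\xi$ is degenerate, so $j^*\xi=0$.

We claim that
$$
j_*:KK_*^\Gamma(C_0(Y),\C)\longrightarrow KK_*^\Gamma(C_0(Y),C(\oY))
$$
is an isomorphism. This is a case of the going-down principle \cite{CEO}, and the proof is short. For any $\Gamma$-algebra $B$ there is a natural isomorphism $KK^\Gamma_*(C_0(\Gamma\times\R^k),B)\cong K_{*+k}(B)$. As $\oY$ is contractible, $j$ induces an isomorphism in $K$-theory. So the claim holds with $\Gamma\times\R^k$ in place of $Y$. The complex $Y$ is built from finitely many such equivariant open cells, and the extensions given by its skeleta are equivariantly semisplit. The claim follows by induction over the skeleta and the five lemma.

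Thus $[\iota]=j_*e$ for some $e\in KK^\Gamma_0(C_0(Y),\C)$. Taking Kasparov products,
$$
\sigma(M,u)=[\iota]\otimes_{C(\oY)}\xi=e\otimes_\C[j]\otimes_{C(\oY)}\xi=e\otimes_\C j^*\xi=0. \qedhere
$$
\end{proof}

Let $\Pi$ be the projection of $\Omega$ onto $\cZ^m$. With $\sgn(0)=0$, set
$$
T=P_{m+1}\sgn(D)P_m .
$$
This is a partial isometry from $\cC^m$ onto $\cB^{m+1}$, so $\Pi=P_m-T^*T$. In particular, $\Pi$ is pseudolocal if $T$ is.

\begin{proposition}\label{mass}
We have $\sigma(M,u)=0$ in each of the following cases:
\begin{itemize}
\item[(i)] $n=2m$, $\cH^m=0$, and $\Pi$ is pseudolocal;
\item[(ii)] $n=2m+1$, and $T$ is pseudolocal.
\end{itemize}
\end{proposition}

\begin{proof}
Consider the subspaces
\begin{align*}
L&=\Omega^0\oplus\dots\oplus\Omega^{m-1}\oplus\cZ^m,\\
\gamma L&=\cH^{n-m}\oplus\cC^{n-m}\oplus\Omega^{n-m+1}\oplus\dots\oplus\Omega^n .
\end{align*}
The first is the sum of the $\cH^p$ for $p\leq m$ and the $\cC^p\oplus\cB^{p+1}$ for $p<m$. So $L$ reduces $D$, and so does $\gamma L$. In both cases the projection $\Pi_L=P_0+\dots+P_{m-1}+\Pi$ onto $L$ is pseudolocal, and there is an orthogonal decomposition
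$$
\Omega=L\oplus E\oplus\gamma L .
$$
In case (i) we have $E=0$, because $\cH^m=0$, and we set $S=0$. In case (ii) we have $E=\cC^m\oplus\cB^{m+1}$, and we set $S=T+T^*$. Thus $E$ reduces $D$ and $\gamma$. The operator $S$ is pseudolocal, equals $\sgn(D)$ on $E$, and vanishes on $E^\perp$. Its square is the projection onto $E$.

Let $\varepsilon=\sum_p(-1)^pP_p$, and put
$$
\mu=\varepsilon\,(\Pi_L-\gamma\Pi_L\gamma).
$$
The operator $\varepsilon$ anticommutes with $D$, commutes with $\Pi_L$ and $\gamma\Pi_L\gamma$, and satisfies $\gamma\varepsilon=(-1)^n\varepsilon\gamma$. Hence $\mu$ is self-adjoint and pseudolocal, and
$$
\mu D=-D\mu,\qquad \mu^2=1-S^2,\qquad \gamma\mu=(-1)^{n+1}\mu\gamma .
$$
Now set
$$
F=S+(1-S^2)\vartheta(D)+\mu(1+D^2)^{-1/2}.
$$
On $E$ this is $\sgn(D)$. On $E^\perp$ it is $(D+\mu)(1+D^2)^{-1/2}$, and there $(D+\mu)^2=D^2+1$. So $F$ is a self-adjoint involution. It is $\Gamma$-invariant, it satisfies $\gamma F=(-1)^{n+1}F\gamma$, and it is pseudolocal by Lemma \ref{calculus}. Finally,
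$$
F-\vartheta(D)=(\sgn-\vartheta)(D)\,S^2+(1+D^2)^{-1/2}\mu ,
$$
and $|\sgn(x)-\vartheta(x)|\leq(1+x^2)^{-1/2}$. So $F-\vartheta(D)$ is $(1+D^2)^{-1/2}$ times a bounded operator. Since $\tilde u$ is proper, $f(F-\vartheta(D))$ is compact for $f\in C_0(Y)$, and Proposition \ref{vanish} applies.
\end{proof}

\section{Regularity of kernel projections}\label{regular}

In this section we introduce the condition which replaces the transverse smoothness assumed in \cite{BH}. For the infinite cyclic group it is the Sobolev condition $H^{1/2}$ on the dual circle.

\begin{definition}
A bounded equivariant operator $a$ on $\ell^2(\Gamma;\cK)$ is \emph{regular} if
$$
\sum_{g\in\Gamma}(1+|g|)\,\|\hat a(g)\|_\HS^2<\infty .
$$
\end{definition}

\begin{lemma}\label{compact}
Let $a$ be regular. Then $[a,f]$ is compact on $\ell^2(\Gamma;\cK)$ for every $f\in C(\oG)$. A regular operator on $\Omega$ is pseudolocal.
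\end{lemma}

\begin{proof}
Let $U,V\subset\oG$ have disjoint closures, and let $B\subset\Gamma$ be the finite set given by (H1). Fix $g\in\Gamma$ and a geodesic from the identity to $g$. If $x\in U$ and $xg\in V$, the translate of this geodesic by $x$ meets $B$. So $x\in Bv^{-1}$ for one of the $|g|+1$ vertices $v$ of the geodesic, and there are at most $|B|(|g|+1)$ such $x$. Therefore
$$
\|1_U\,a\,1_V\|_\HS^2=\sum_g\#\{x\in U\cap\Gamma: xg\in V\}\,\|\hat a(g)\|_\HS^2
\leq|B|\sum_g(1+|g|)\|\hat a(g)\|_\HS^2<\infty .
$$

Let $f$ be real and $\delta>0$. Denote by $q_k$ the characteristic function of the set where $k\delta\leq f<(k+1)\delta$. Only finitely many $q_k$ are non-zero, and $f_\delta=\sum k\delta\,q_k$ is within $\delta$ of $f$. We have
$$
[a,f_\delta]=\sum_{k,l}(l-k)\delta\;q_k\,a\,q_l .
$$
The terms with $|k-l|\geq2$ are Hilbert-Schmidt, by the previous paragraph. The remaining terms add up to an operator of norm at most $2\delta\|a\|$. So $[a,f]$ is within $4\delta\|a\|$ of a compact operator for every $\delta$, and is compact.

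Now let $a$ act on $\Omega$ and let $f\in C(\oY)$. Let $f^\flat$ be the function on $X$ which equals $f(x)$ on $x\cF$, for $x\in\Gamma$. We have just seen that $[a,f^\flat]$ is compact. By (H2), $f-f^\flat$ tends to zero at infinity. As $a1_{x\cF}$ and $1_{x\cF}a$ are Hilbert-Schmidt, $[a,f-f^\flat]$ is compact too.
\end{proof}

\begin{definition}\label{walls}
A \emph{linear wall structure} on $\Gamma$ consists of a measure preserving action of $\Gamma$ on a $\sigma$-finite measure space $(\cW,\nu)$, and a measurable set $W\subset\cW$, such that $\ell(g):=\nu(gW\triangle W)$ is finite for every $g$ and
$$
|g|\leq C\,(1+\ell(g))
$$
for some constant $C$.
\end{definition}

Cubulated groups have linear wall structures. Take for $\cW$ the set of half-spaces of the cube complex with the counting measure, and for $W$ the set of half-spaces containing a fixed vertex $o$. Then $\ell(g)$ is twice the distance from $o$ to $go$ in the $1$-skeleton, which is quasi-isometric to $\Gamma$. Convex cocompact groups of isometries of a real hyperbolic space also have them. There $\cW$ is the space of half-spaces with its invariant measure, and $\ell(g)$ is proportional to the distance from $o$ to $go$ by the Crofton formula \cite{Ro}.

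\begin{proposition}\label{kernel}
Suppose that $\Gamma$ has a linear wall structure. Let $A:\ell^2(\Gamma;\C^k)\to\ell^2(\Gamma;\C^l)$ be an equivariant operator with finitely many non-zero coefficients. Then the projection $P$ onto the kernel of $A$ is regular.
\end{proposition}

\begin{proof}
Let $\cM=M_k(\C)\otimes(L^\infty(\cW)\rtimes\Gamma)$ be the von Neumann crossed product, with its canonical unitaries $u_g$. As $\nu$ is invariant, it induces a faithful normal semifinite trace $\Tr$ on $\cM$. If $b\in\cM$ has Fourier series $\sum b_gu_g$, then
$$
\Tr(b^*b)=\sum_g\int_\cW\|b_g\|_\HS^2\,d\nu .
$$
The map $a\mapsto\sum\hat a(g)u_g$ identifies the equivariant operators on $\ell^2(\Gamma;\C^k)$ with a von Neumann subalgebra of $\cM$. Since $[u_g,1_W]=(1_{gW}-1_W)u_g$, we have for each such $a$
\begin{equation}\label{parseval}
\Tr\big([a,1_W]^*[a,1_W]\big)=\sum_g\ell(g)\,\|\hat a(g)\|_\HS^2 .
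\end{equation}

For $b\in\cM$, let $\rk(b)$ be the trace of the projection onto the closure of its range. This rank is subadditive, it does not increase under multiplication by elements of $\cM$ on either side, and $\Tr(b^*b)\leq\|b\|^2\rk(b)$.

Put $\Lambda=A^*A$. It has finitely many non-zero coefficients, and the range of $\hat\Lambda(g)(1_{gW}-1_W)u_g$ lies in that of $1_{gW\triangle W}$. So
$$
\rk[\Lambda,1_W]\leq\rho:=k\sum_{\hat\Lambda(g)\neq0}\ell(g)<\infty .
$$
For $t>0$, let $R_t=(1+t\Lambda)^{-1}$. Then
$$
[R_t,1_W]=-t\,R_t\,[\Lambda,1_W]\,R_t .
$$
The right side has rank at most $\rho$, and the left side has norm at most $2$. By \eqref{parseval},
$$
\sum_g\ell(g)\,\|\hat R_t(g)\|_\HS^2\leq4\rho\qquad\text{for all } t>0 .
$$
As $t\to\infty$, $R_t$ converges strongly to $P$, so each coefficient of $R_t$ converges to that of $P$. By Fatou's lemma the same bound holds for $P$. We also have $\|P\|_\Gamma^2\leq k$ and $|g|\leq C(1+\ell(g))$, so $P$ is regular.
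\end{proof}

\section{Proof of Main Theorem}\label{proof}

We can now state the main result.

\begin{theorem}\label{main}
Let $M$ be a closed aspherical smooth manifold of dimension $2m$ whose fundamental group is hyperbolic and cubulated. Then $b_m^{(2)}(M)>0$. Equivalently, for every Riemannian metric on $M$, the universal cover carries a non-zero $L^2$ harmonic $m$-form.
\end{theorem}

It is a special case of the first part of the following theorem, in which $M$ need not be aspherical.

\begin{theorem}\label{strong}
Let $\Gamma$ be a torsion-free hyperbolic group, $M$ a closed connected oriented Riemannian $n$-manifold, and $u:M\to B\Gamma$ a map with $\sigma(M,u)\neq0$.
\begin{itemize}
\item[(i)] If $n=2m$ and $\Gamma$ has a linear wall structure, then $b_m^{(2)}(M;\Gamma)>0$.
\item[(ii)] If $n=2m$, then either $b_m^{(2)}(M;\Gamma)>0$ or $\int_0^1\lambda^{-1}dN(\lambda)=\infty$.
\item[(iii)] If $n=2m+1$, then $\int_0^1\lambda^{-1}dN(\lambda)=\infty$.
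\end{itemize}
Whenever this integral diverges, $\alpha\leq1$.
\end{theorem}

To deduce Theorem \ref{main}, we may pass to a double cover and assume that $M$ is oriented. This changes neither the universal cover nor the hypotheses. The group $\Gamma=\pi_1(M)$ is torsion-free, and the classifying map $u$ is a homotopy equivalence. So $\sigma(M,u)\neq0$ by \eqref{essential}, and part (i) applies.

In view of Proposition \ref{mass}, the proof of Theorem \ref{strong} comes down to showing that $\Pi$, respectively $T$, is pseudolocal. We begin with $\Pi$, for which we must pass from cochains to forms.

Fix a smooth triangulation of $M$, order its vertices, and lift it to $X$. Choose a lift of each simplex of $M$. This identifies the $\ell^2$ cochains of each degree with a space $\ell^2(\Gamma;\C^k)$, and the coboundary becomes an equivariant operator with finitely many non-zero coefficients. Let $Z$ be the space of $\ell^2$ cocycles of degree $m$, and $P$ the projection onto it.

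Let $\wh$ be the Whitney map from $\ell^2$ cochains to $L^2$ forms, see \cite{Do}. It is a bounded equivariant chain map, and it sends the elementary cochain of a simplex to a form supported in the star of that simplex. Let $\cE$ be the Hilbert space of forms $\eta\in\cC^{m-1}$ with $d\eta\in\Omega^m$, with the graph norm. The next lemma is part of the $L^2$ de Rham theorem, and we recall the proof.

\begin{lemma}\label{derham}
The bounded operator $\Phi:Z\oplus\cE\to\cZ^m$ given by $\Phi(z,\eta)=\wh z+d\eta$ is surjective.
\end{lemma}

\begin{proof}
Let $\omega\in\cZ^m$ and put $\omega'=e^{-D^2}\omega$. Then
$$
\omega-\omega'=d\eta_1,\qquad\eta_1=\int_0^1d^*e^{-sD^2}\omega\,ds ,
$$
and $\eta_1$ is in $L^2$ because $\|d^*e^{-sD^2}\|\leq s^{-1/2}$. The form $\omega'$ is closed and lies in the domain of every power of $D$. The interior elliptic estimates are uniform on $X$ by cocompactness. They show that $\omega'$ is smooth and that $\sum_\tau\sup_\tau|\omega'|^2<\infty$, where $\tau$ runs over the $n$-simplices. So the integrals of $\omega'$ over the $m$-simplices define an element $z\in Z$.

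Dupont \cite{Du} constructed a chain homotopy between the identity and the composition of integration with the Whitney map. It is defined on each closed simplex separately, is compatible with restriction to faces, and is a finite sum of compositions of cone operators and multiplications by Whitney forms. It gives a piecewise smooth form $\eta_2$, compatible along faces, with
$$
\omega'=\wh z+d\eta_2,\qquad \sup_\tau|\eta_2|\leq C\sup_\tau|\omega'|\quad\text{for all }\tau .
$$
Thus $\eta_2$ is in $L^2$, and by compatibility the first equation also holds in the sense of distributions. If $\eta$ is the component of $\eta_1+\eta_2$ in $\cC^{m-1}$, then $\eta\in\cE$ and $\omega=\Phi(z,\eta)$.
\end{proof}

\begin{proposition}\label{closed}
If $\Gamma$ has a linear wall structure and $m\geq1$, then $\Pi$ is pseudolocal.
\end{proposition}

\begin{proof}
It suffices to show that $(1-\Pi)f\,\Pi$ is compact for every $f\in C(\oY)$, since we may then replace $f$ by $\bar f$ and take adjoints. By uniform approximation we may replace $f$ by one of its smoothings $h$. The operator $\Phi$ is a surjection of Hilbert spaces, so it has a bounded right inverse. We therefore need only show that $(1-\Pi)h\Phi$ is compact, and we treat the two summands in turn.

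Let $\eta\in\cE$. The form $d(h\eta)=h\,d\eta+dh\wedge\eta$ is closed and in $L^2$, so
$$
(1-\Pi)\,h\,d\eta=-(1-\Pi)(dh\wedge\eta).
$$
As $d^*\eta=0$, the space $\cE$ embeds continuously in the domain of $D$. Since $dh$ tends to zero at infinity, the map $\eta\mapsto dh\wedge\eta$ is compact from $\cE$ to $\Omega^m$.

Next let $z\in Z$, and let $f$ act on cochains through its restriction to $\Gamma$. We have $fz=Pfz+[f,P]z$, and $(1-\Pi)\wh P=0$ because $\wh$ is a chain map. Hence
$$
(1-\Pi)\,h\,\wh z=(1-\Pi)(h\wh-\wh f)z+(1-\Pi)\,\wh\,[f,P]z .
$$
The commutator $[f,P]$ is compact, by Proposition \ref{kernel} and Lemma \ref{compact}. If $z_x$ is an elementary cochain located at $x\in\Gamma$, then
$$
(h\wh-\wh f)z_x=(h-f(x))\,\wh z_x .
$$
The supports of these forms have uniformly bounded overlap. By (H2), and since $h-f$ vanishes at infinity, their norms tend to zero as $|x|\to\infty$. So $h\wh-\wh f$ is compact, and the proof is complete.
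\end{proof}

We turn to $T$. Here the group is an arbitrary hyperbolic group, and we argue as in \cite{BH}: the time $t$ approximation spreads over a distance $t$, and the scarcity of spectrum below $1/t$ pays for this.

\begin{proposition}\label{density}
If \eqref{dini} holds, then $T$ is pseudolocal.
\end{proposition}

\begin{proof}
Choose a real odd function $\psi$ whose derivative is a Schwartz function with integral $2$ and with Fourier transform supported in $[-1,1]$. Then $1-\psi$ decreases rapidly at $+\infty$. For integers $t\geq1$, set
$$
T_t=P_{m+1}\,\psi(tD)\,P_m .
$$
By the unit propagation speed of $e^{isD}$, the operator $T_t$ has propagation at most $t$. By cocompactness, there is a constant $C_1$ such that the coefficients of $T_t$ vanish for $|g|>C_1t$, for every $t\geq1$.

An odd function of $D$ annihilates $\cH^m$, maps $\cB^m$ into $\Omega^{m-1}$, and maps $\cC^m$ into $\Omega^{m+1}$. So $(T-T_t)^*(T-T_t)$ equals $(1-\psi(t|D|))^2$ on $\cC^m$ and vanishes on its orthogonal complement. Thus
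$$
\|T-T_t\|_\Gamma^2=\int_0^\infty(1-\psi(t\lambda))^2\,dN(\lambda).
$$
For $\lambda>0$ we have
$$
\sum_{t\geq1}(1-\psi(t\lambda))^2\leq C\sum_{t\geq1}(1+t\lambda)^{-n-2}\leq C\,\lambda^{-1}(1+\lambda)^{-n}.
$$
The right side is integrable against $dN$: near zero by \eqref{dini}, and near infinity because $N(\lambda)=O(\lambda^n)$. Hence
\begin{equation}\label{summable}
\sum_{t\geq1}\|T-T_t\|_\Gamma^2<\infty .
\end{equation}

Put $a=T-T_1$. For $|g|>C_1t$, the operators $a$ and $T-T_t$ have the same coefficient at $g$. So
$$
\sum_{|g|>C_1t}\|\hat a(g)\|_\HS^2\leq\|T-T_t\|_\Gamma^2 .
$$
Summing over $t$ and using \eqref{summable}, which also gives $\|a\|_\Gamma<\infty$, we see that $a$ is regular. It is pseudolocal by Lemma \ref{compact}. The operator $T_1$ is pseudolocal by Lemma \ref{calculus}, and therefore so is $T=a+T_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{strong}]
Suppose that $n=2m$ and $b_m^{(2)}(M;\Gamma)=0$, so that $\cH^m=0$. If $\Gamma$ has a linear wall structure, then $\Pi$ is pseudolocal by Proposition \ref{closed}. If \eqref{dini} holds, then $\Pi=P_m-T^*T$ is pseudolocal by Proposition \ref{density}. In either case Proposition \ref{mass}(i) gives $\sigma(M,u)=0$, contrary to the hypothesis. This proves (i) and (ii).

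If $n=2m+1$ and \eqref{dini} holds, then Propositions \ref{density} and \ref{mass}(ii) give $\sigma(M,u)=0$. This proves (iii). The last assertion holds because $\alpha>1$ implies \eqref{dini}.
\end{proof}

\section{Fibrations, finite covers and odd dimensions}\label{applications}

The first corollary draws topological conclusions from Theorem \ref{main}.

\begin{corollary}\label{topology}
Let $M$ be a closed aspherical smooth manifold of dimension $2m$ whose fundamental group is hyperbolic and cubulated.
\begin{itemize}
\item[(i)] No finite cover of $M$ fibers over the circle.
\item[(ii)] There is a tower of finite regular covers $M_i\to M$, of degrees $k_i\to\infty$, such that $b_m(M_i;\Q)/k_i$ converges to a positive limit.
\item[(iii)] If $b_p^{(2)}(M)=0$ for all $p\neq m$, then the Euler characteristic satisfies the strict Hopf inequality $(-1)^m\chi(M)>0$.
\end{itemize}
\end{corollary}

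\begin{proof}
A finite cover of $M$ satisfies the same hypotheses as $M$, and all $L^2$-Betti numbers of a closed manifold which fibers over the circle vanish \cite[Theorem 1.39]{Lu}. This gives (i). By Agol's theorem \cite{Ag}, $\pi_1(M)$ is residually finite. For a chain of finite index normal subgroups with trivial intersection, $b_m(M_i;\Q)/k_i$ converges to $b_m^{(2)}(M)$ by L\"uck's approximation theorem \cite[Theorem 13.3]{Lu}. This gives (ii). Finally, $\chi(M)$ is the alternating sum of the $L^2$-Betti numbers, which gives (iii).
\end{proof}

In odd dimensions no wall structure is needed. The next corollary applies to every closed negatively curved manifold of odd dimension, and it sharpens the statement that zero is in the spectrum.

\begin{corollary}\label{odd}
Let $M$ be a closed aspherical smooth manifold of dimension $2m+1$ with hyperbolic fundamental group. Then the middle Novikov-Shubin invariant of its universal cover is at most $1$.
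\end{corollary}

\begin{proof}
Pass to the orientation cover, which does not change $\alpha$, and apply \eqref{essential} and Theorem \ref{strong}(iii).
\end{proof}

The bound is attained by every closed real hyperbolic manifold of odd dimension \cite[Theorem 5.12]{Lu}. Hyperbolicity of the group cannot be dropped from either corollary, nor from Theorem \ref{main}. Indeed, the $n$-torus has a cubulated fundamental group, all its $L^2$-Betti numbers vanish, and $\alpha=n$.

\begin{remark}
The wall structure enters only through Proposition \ref{kernel}, applied to one coboundary operator. An infinite group with property (T) has no linear wall structure, since $g\mapsto1_{gW}-1_W$ would be an unbounded cocycle with values in $L^2(\cW)$. To extend Theorem \ref{main} to all hyperbolic groups, and so to all closed negatively curved manifolds of even dimension, it would be enough to show that the projection onto the $\ell^2$ cocycles of degree $m$ commutes with $C(\oG)$ modulo compact operators.
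\end{remark}

\end{document}
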